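\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[authoryear,square]{natbib}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\beff}{\beta_{\rm eff}}
\newcommand{\con}{\leftrightarrow}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Screening and critical exponents of the Coulomb gas]
{Screening and critical exponents of the two dimensional Coulomb gas at arbitrary activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two dimensional lattice Coulomb gas is expected to have two phases, separated by the Berezinskii--Kosterlitz--Thouless line. For small activity, Falco constructed a curve along which the fractional charge correlations have the predicted critical decay. In this paper we prove, for every activity, that: a) there is a single screening transition, and truncated charge correlations decay exponentially at all temperatures above it; b) at and below the transition the effective inverse temperature is at least $8\pi$; c) below the transition, outside a countable set of temperatures, all fractional charge correlations have the predicted exponent. For small activity the transition lies on Falco's curve, which solves a problem he left open.
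\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The two dimensional Coulomb gas is a neutral system of charges $\pm1$ with a logarithmic pair potential. Its state depends on the activity $z$ and the inverse temperature $\beta$. The phases can be told apart by inserting two probes, of charges $\eta$ and $-\eta$, at separation $x$. The resulting ratio of partition functions is the charge correlation $\rho_\eta(x)$.

The theory of \citet{Ber71}, \citet{KT73} and \citet{Kos74} predicts one transition line in the $\beta$--$z$ plane, the BKT line, with the following properties. We write $\|\eta\|$ for the distance from $\eta$ to $\Z$.
\begin{enumerate}[a.]
\item On the high temperature side, the \emph{plasma phase}, probes are screened and truncated correlations decay exponentially.
\item On the low temperature side, the \emph{dipole phase}, there is an effective inverse temperature $\beff>8\pi$, and $\rho_\eta(x)$ decays like $|x|^{-2\kappa}$ with
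\begin{equation}\label{kappa}
\kappa=\frac{\beff}{4\pi}\|\eta\|^2 .
\end{equation}
\item On the line, $\beff=8\pi$ and the power law has logarithmic corrections.
\end{enumerate}

\citet{FS81} proved that $\rho_\eta$ lies between two power laws when $\beta$ is large. \citet{MK91} reached every $\beta>8\pi$ for small $z$, and \citet{DH00} controlled the renormalization group flow in that regime. \citet{Fa12,Fa13} constructed, for small $z$, a curve $\beta=\beta_{\rm BKT}(z)$, and proved that along it $\rho_\eta$ obeys \eqref{kappa} with $\beff=8\pi$ and with the predicted logarithms. In the first remark after his main theorem he left open whether truncated correlations decay exponentially for all $\beta<\beta_{\rm BKT}(z)$, that is, whether his curve is the boundary of the plasma phase. Screening had been proved far from the curve by \citet{Yan87}. Recently \citet{Bh26} obtained a mass gap, with Dirichlet conditions, along the asymptotically free trajectory that leaves the point $(\beta,z)=(8\pi,0)$.

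More is known at $z=\infty$, where the gas is dual to the integer valued discrete Gaussian model. \citet{La22} proved that the transition of that model is sharp, and \citet{DL26} proved Debye screening in the disordered phase. For large $\beta$, \citet{BPR24} found the Gaussian scaling limit, and \citet{Pa22} treated microscopic correlations. The work closest to ours is \citep{OAI26}. It gives the Gaussian scaling limit in the whole rough phase, the alternative $\beff=0$ or $\beff\ge8\pi$, and the value $8\pi$ at the threshold. For hierarchical models see \citep{BH24}.

The aim of this paper is to treat all finite activities and all temperatures. We prove prediction a.\ in full. We prove prediction b.\ at the level of exponents, for all but countably many $\beta$. We also identify Falco's curve with the transition line. No expansion is used.

Two difficulties go beyond the analysis of scaling limits of integer heights. First, at finite $z$ the dual field is continuous, and it might cross a large box while staying just above a minimum of its potential. So localization does not immediately give exponential decay. Second, $\rho_\eta(x)$ is a polynomially small expectation of a microscopic observable, and a scaling limit does not determine it. These points are treated in Sections \ref{s:plasma} and \ref{s:exp}.

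\section{Definition and Results}
Let $\Lambda=(\Z/N\Z)^2$ and $\lambda(p)=\sum_{j=1,2}(2-2\cos p_j)$. The electrostatic potential is
\[
W_\Lambda(x)=\frac1{|\Lambda|}\sum_{p\ne0}\frac{e^{ipx}-1}{\lambda(p)},
\]
where $p$ runs over the reciprocal lattice. Charges $\sigma_i$ at sites $x_i$ have energy $H=\sum_{i<j}\sigma_i\sigma_jW_\Lambda(x_i-x_j)$, and
\[
Z_\Lambda=\sum_{n\ge0}\frac{z^n}{n!}\sum_{x_1,\dots,x_n\in\Lambda}\ \sum_{\substack{\sigma_i=\pm1\\ \sum\sigma_i=0}}e^{-\beta H}.
\]
Let $Z^{\eta,x}_\Lambda$ be the same sum with two more charges included in $H$, namely $\eta$ at $0$ and $-\eta$ at $x$. This is the model of \citep{Fa13}. Define
\begin{equation}\label{limits}
\rho_\eta(x)=\lim_{N\to\infty}\frac{Z_\Lambda^{\eta,x}}{Z_\Lambda},
\qquad
\beff=-\lim_{|x|\to\infty}\frac{\pi}{\ln|x|}\,\partial_\eta^2\rho_\eta(x)\Big|_{\eta=0}.
\end{equation}
Thus $\beta/\beff$ is the dielectric constant seen by infinitesimal probes.

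We use Falco's theorem \citep[Theorem 2.1]{Fa13} only in the following form, and only for part d.\ below: there is $z_0>0$ such that, for $0<z\le z_0$ and $\beta=\beta_{\rm BKT}(z)$,
\begin{equation}\label{falco}
\rho_{1/2}(x)=C(z)\,|x|^{-1}(\ln|x|)^{1/2}(1+o(1)),\qquad C(z)>0,
\end{equation}
the infinite volume limit being taken along a geometric sequence of $N$.

\begin{theorem}\label{main}
Fix any $z>0$. The limits \eqref{limits} exist for every $\beta>0$ and $\eta\in\R$. There is $\beta_c=\beta_c(z)\in[8\pi,\infty)$ with the following properties.
\begin{enumerate}[a.]
\item If $\beta<\beta_c$, then $\beff=0$. There are $m_\eta>0$, and $C,c>0$ independent of $\eta$, such that
\begin{equation}\label{screen}
|\rho_\eta(x)-m_\eta^2|\le Ce^{-c|x|}.
\end{equation}
\item If $\beta\ge\beta_c$, then $\beff\ge8\pi$, and $\rho_\eta(x)\to0$ as $|x|\to\infty$ for every $\eta\notin\Z$. On $[\beta_c,\infty)$ the function $\beff(\beta)$ is right continuous and strictly increasing.
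\item If $\beta>\beta_c$, then for every $\eta$, as $|x|\to\infty$,
\begin{equation}\label{exponents}
|x|^{-\frac{\beff(\beta)}{2\pi}\|\eta\|^2-o(1)}\le\rho_\eta(x)\le|x|^{-\frac{\beff(\beta-)}{2\pi}\|\eta\|^2+o(1)},
\end{equation}
where $\beff(\beta-)$ is the left limit. The lower bound also holds at $\beta_c$. In particular, for $\beta>\beta_c$ outside a countable set independent of $\eta$, $\rho_\eta(x)=|x|^{-2\kappa+o(1)}$ with $\kappa$ given by \eqref{kappa}.
\item If $z\le z_0$, then $\beta_c(z)=\beta_{\rm BKT}(z)$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}[a.]
\item Parts a.\ and d.\ answer Falco's question. Together with part c., they extend his description of $\rho_\eta$ from the curve to both of its sides.
\item The constant in \eqref{screen} is positive for fractional charges too. The plasma screens every probe, and $m_\eta^2$ is the quantity to subtract in the truncation.
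\item The proof gives exponential clustering for any number of probes when $\beta<\beta_c$ (Theorem \ref{t:plasma}), and a Gaussian free field limit for the dual field when $\beta\ge\beta_c$ (Theorem \ref{t:eff}).
\item The theorem falls short of the complete BKT picture. We do not prove that $\beff(\beta_c)=8\pi$, or that $\beff$ is continuous above $\beta_c$. For large $z$, our only upper bound on the line itself is $\rho_\eta(x)\to0$. So the logarithmic corrections are still known only for small $z$.
\end{enumerate}

From now on $z>0$ is fixed and $\tau=1/\beta$. The constants $C,c>0$ may depend on $\beta,z$ and may change from line to line. On the lattice, $|x|$ is the maximum norm.

\section{Strategy of the Proof}
\subsection{Sine-Gordon measures}
For a finitely supported real $f$, set $\f(f)=\sum_xf_x\f_x$. The \emph{charge} of $f$ is $\sum_xf_x$, and $f$ is \emph{neutral} if its charge is zero. Orient the edges along the axes, and set $\nabla\f(g)=\sum_eg_e\nabla_e\f$.

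On a finite connected graph $D$ consider the weight
\begin{equation}\label{weight}
\exp\Big\{-\frac\tau2\sum_{e}(\nabla_e\f)^2+2z\sum_x\cos\f_x\Big\}\,d\f .
\end{equation}
It is unchanged if $2\pi$ is added to all the $\f_x$. It therefore defines a probability measure $\mu_D$ on fields modulo this shift, the \emph{free} measure. Its lift to $\R^D$, with mass one per period, is $\tilde\mu_D$. For finite $D\subset\Z^2$, the \emph{Dirichlet} measure $\mu^0_D$ is obtained by setting $\f=0$ outside $D$ and including all edges that meet $D$. For any measure we write
\[
F(f)=\la\cos\f(f)\ra,\qquad M(f)=\la e^{\f(f)}\ra,\qquad V(f)=\la\f(f)^2\ra,
\]
with the same labels as the measure. For a free measure, $M$ and $V$ are defined on neutral $f$, and $F$ on $f$ of integer charge. Expansion in $z$ shows that $F_D>0$. It also gives the sine-Gordon identity \citep[Appendix A]{Fa13}
\begin{equation}\label{sg}
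Z_\Lambda^{\eta,x}/Z_\Lambda=F_\Lambda(\eta\delta_0-\eta\delta_x).
\end{equation}

\subsection{Correlation inequalities}
A \emph{cosine measure} is a probability measure on $\R^n$ with density proportional to $\exp\{-\frac12Q(\f)+\sum_jz_j\cos\f(a_j)\}$, where $Q$ is a positive definite form and $z_j\ge0$. Write $\mu\preceq\mu'$ if $Q\le Q'$ and $z_j\le z_j'$ for all $j$.

\begin{lemma}\label{ineq}
Cosine measures have the following properties.
\begin{enumerate}[a.]
\item If $\mu\preceq\mu'$, then $0<F\le F'$, $M\ge M'$ and $V\ge V'$.
\item One has
\begin{equation}\label{rsd}
F(f+g)F(f-g)\ge F(f)^2F(g)^2 .
\end{equation}
Moreover $F\ge e^{-V/2}$, $M\ge e^{V/2}$, the function $\ln F+V/2$ is convex, and $\Cov(\f(f)^2,\f(g)^2)\ge2\Cov(\f(f),\f(g))^2$.
\item If $\mu\preceq\mu'$, then $\ln(F'/F)\le e^{V}\sqrt{V-V'}$.
\item Let $G_\theta=\exp\{\gamma\sum_i\cos(\f(u_i)-\theta_i)\}$ with $\gamma\ge0$. The ratio $\la G_\theta\ra/\la G_0\ra$ is nonincreasing in $Q$.
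\end{enumerate}
\end{lemma}
The proof is in Appendix \ref{app}. Part a.\ is due to \citet{Gi70} and \citet{FP78}. For Gaussians on lattices, part b.\ is due to \citet{RSD17}. Part c.\ is in the spirit of \citet{Le77}, and part d.\ follows \citet{MMP78}.

We also use the order and the lemma for limits of cosine measures. Free measures arise by adding $m^2\sum\f_x^2$ to $Q$ and letting $m\to0$. A constraint $\f(f)=0$ is the limit of a large quadratic term, and a constraint $\f(f)\in2\pi\Z$ is the limit of a large cosine term. So imposing such constraints moves a measure up in the order. Deleting edges or increasing $\beta$ moves it down.

Here are three consequences. First, comparison with $z=0$ gives, for free and Dirichlet measures,
\begin{equation}\label{gd}
\la e^{\nabla\f(g)}\ra\le e^{\beta\|g\|_2^2/2},\qquad \la\nabla\f(g)^2\ra\le\beta\|g\|_2^2 .
\end{equation}

Second, as $D\uparrow\Z^2$, $F_D$ increases to a limit $F$, and $F_D^0$ decreases to a limit $F^0$. The first limit defines a Gibbs state $\mu$ on fields modulo the shift, with lift $\tilde\mu$. It is invariant under lattice symmetries and under $\f\mapsto-\f$. By the Gibbs property, local marginals converge in total variation. Unlabelled $F,M,V$ now refer to $\mu$. If a square $D$ contains $\supp f$ and $N$ is large, then $F_D(f)\le F_\Lambda(f)\le F^0_D(f)$. Hence
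\begin{equation}\label{sandwich}
F=F^0\text{ on neutral functions}\quad\Longrightarrow\quad\rho_\eta(x)=F(\eta\delta_0-\eta\delta_x).
\end{equation}

Third, let $f_1,\dots,f_n$ be linearly independent and of charge one, with $V_D(f_i-f_j)\le C$ along the edges of some tree on $\{1,\dots,n\}$. Then
\begin{equation}\label{dens}
\text{the density of $(\f(f_i))_{i\le n}$ at the origin, under $\tilde\mu_D$, is at least $c^n$.}
\end{equation}
Indeed, by Fourier inversion this density is a sum, over the total charge, of integrals of $F_D>0$. Keep only the neutral term, use $F_D\ge e^{-V_D/2}$, and apply Hadamard's inequality to the covariance matrix of the increments along the tree. The same proof works if independent centered Gaussian variables of bounded variance are added to the $\f(f_i)$.

\subsection{Intermediate results}
A \emph{block} $B$ is a square of $\ell\times\ell$ sites. Let $u_B$ be the uniform probability on $B$, and $\bar\f_B=\f(u_B)$. Let $u^E,u^W,u^N,u^S$ be the uniform probabilities on its four sides. Define
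\[
a_\ell=V_B(u^E-u^W),\qquad b_\ell=1-F_B(u_B).
\]
The first quantity measures how easily the field tilts. The second is small when its average is close to $2\pi\Z$.

For neutral $f$, let $\cE(f)=(2\pi)^{-2}\int|\hat f(p)|^2\lambda(p)^{-1}dp$. A sequence of neutral functions $f_n$ is \emph{macroscopic} if $\cE(f_n)$ is bounded and $\|f_n\|_2\to0$.

\begin{theorem}\label{t:eff}
The limit $a(\beta)=\lim_\ell a_\ell\in[0,\beta]$ exists. It is nondecreasing and right continuous, and it is strictly increasing where it is positive. For every macroscopic sequence,
\begin{equation}\label{clt}
V(f_n)=a\,\cE(f_n)+o(1),\qquad \ln M(f_n)=\frac a2\cE(f_n)+o(1).
\end{equation}
\end{theorem}

\begin{theorem}\label{t:gap}
Either $a=0$ or $a\ge8\pi$. If $a=0$, then $\liminf_j b_{2^j}=0$.
\end{theorem}

These two theorems are counterparts, at finite activity, of the structural results of \citep[Section 2]{OAI26}. There the coefficient is also defined through free squares, and the same alternative is proved for integer heights. We give complete proofs for the present model.

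\begin{theorem}\label{t:plasma}
Suppose that $a(\beta_0)=0$ and $\beta<\beta_0$. Then $F=F^0$ on neutral functions, and $F^0(f)>0$ for every $f$. If the supports of $f$ and $g$ are at distance $d$, then
\[
|F^0(f+g)-F^0(f)F^0(g)|\le C(|\supp f|+|\supp g|)e^{-cd}.
\]
\end{theorem}

\begin{theorem}\label{t:dipole}
Suppose that $a>0$. Then $F=F^0$ on neutral functions, $\rho_\eta(x)\to0$ for $\eta\notin\Z$, and $\rho_\eta(x)\ge|x|^{-a\|\eta\|^2/2\pi-o(1)}$.
\end{theorem}

\begin{theorem}\label{t:upper}
If $a$ is positive and continuous at $\beta$, then $\rho_\eta(x)\le|x|^{-a\|\eta\|^2/2\pi+o(1)}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Set $\beta_c=\inf\{\beta:a(\beta)>0\}$. By Theorems \ref{t:eff} and \ref{t:gap}, $a=0$ for $\beta<\beta_c$ and $a\ge8\pi$ for $\beta\ge\beta_c$. In particular $\beta_c\ge8\pi$. By Theorems \ref{t:plasma} and \ref{t:dipole}, \eqref{sandwich} applies at every $\beta$. Since $\cE(\delta_0-\delta_x)=\pi^{-1}\ln|x|+O(1)$, \eqref{clt} applied to $(\delta_0-\delta_x)/\sqrt{\ln|x|}$ gives $\beff=a$.

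Parts a.\ and b.\ follow, with $m_\eta=F^0(\eta\delta_0)$. \citet{FS81} proved that the fractional charge correlation tends to zero when $\beta$ is large. Their boundary conditions do not matter here, because $F$ is the smallest limit. Hence $\beta_c<\infty$. The function $\rho_\eta(x)$ is nonincreasing in $\beta$. So Theorem \ref{t:upper}, applied at continuity points $\beta'\uparrow\beta$, gives the upper bound in part c.

Finally, \eqref{falco} excludes $\beta_{\rm BKT}<\beta_c$ by part a. It excludes $\beta_{\rm BKT}>\beta_c$ by part c., because $a(\beta-)>8\pi$ for $\beta>\beta_c$.
\end{proof}

\section{Effective inverse temperature}
In this section we prove Theorem \ref{t:eff}.

\subsection{Spectral density}
For $p\in[-\pi,\pi]^2$ and $v\in\mathbb C^2$, let $g^{p,v}$ equal $v_je^{ipx}$ on the edge $(x,x+e_j)$. Set
\[
S_D(p;v)=\frac1{|D|}\Big\la\Big|\sum_{e\subset D}g^{p,v}_e\nabla_e\f\Big|^2\Big\ra_D\le\beta|v|^2 .
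\]
Call \emph{tile} a rectangle parallel to the axes, or a diagonal rectangle $\{0\le x_1+x_2<2n,\ 0\le x_1-x_2<2\ell\}$. Pave $\Z^2$ with translates of a tile $D'$, and delete each edge of $D$ that is not inside a translate contained in $D$. By Lemma \ref{ineq}a and \eqref{gd},
\[
S_D^{1/2}\le S_{D'}^{1/2}+|v|\big(\beta\,\#\{\text{deleted edges}\}/|D|\big)^{1/2}.
\]
Therefore $S_D$ has the same limit $S$ along all sequences of tiles whose two sides diverge. In terms of blocks $B_\ell$ of side $\ell$,
\begin{equation}\label{inf}
S(p;v)^{1/2}=\inf_\ell\Big[S_{B_\ell}(p;v)^{1/2}+|v|\sqrt{2\beta/\ell}\Big].
\end{equation}
By symmetry $S_{B_\ell}(0;v)=a_\ell|v|^2$. So $a$ exists and $S(0;v)=a|v|^2$.

For $p\ne0$ let $v(p)=(e^{ip_j}-1)_{j=1,2}$. If $v\perp v(p)$, then $g^{p,v}$ is the curl of a bounded function. Summation by parts moves it to the boundary edges of a block, and \eqref{gd} gives $S(p;v)=0$. Thus
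\[
S(p;v)=A(p)\,|\la v,v(p)\ra|^2/\lambda(p)
\]
for some $A(p)\in[0,\beta]$. The Fourier coefficients of $S_{B_\ell}$ are spatial averages of gradient covariances, and they converge to the covariances in $\mu$. By dominated convergence,
\begin{equation}\label{spectral}
V(f)=\int A(p)\frac{|\hat f(p)|^2}{\lambda(p)}\frac{dp}{(2\pi)^2}.
\end{equation}

\begin{lemma}\label{longwave}
$A(p)\to a$ as $p\to0$.
\end{lemma}
\begin{proof}
Each $S_{B_\ell}$ is continuous in $p$, so \eqref{inf} gives $\limsup_{p\to0}A(p)\le a$. We may therefore assume $a>0$.

We compute $S$ by sending first the length of a tile, and then its width, to infinity. At fixed width, the transfer operator between layers, taken modulo $2\pi$, has a strictly positive Hilbert--Schmidt kernel. By the Perron--Frobenius theorem, gradient covariances decay exponentially, uniformly in the length. So the first limit is the spectral density of the infinite free strip, at every momentum.

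Take first a diagonal strip, with layers $\{x_1+x_2=n\}$. Let $J_m$ be the sum of $\nabla_e\f$ over the edges between layers $2m$ and $2m+2$. For $m<m'$, reflection in layer $m+m'+1$ preserves the strip and sends $J_m$ to $-J_{m'}$. The two sides are independent given that layer, so $\la J_mJ_{m'}\ra\le0$. Hence the spectral density of $(J_m)$ is smallest at frequency zero. On each edge, the coefficient of $\sum_me^{2iqm}J_m$ differs from $g^{(q,q),(1,1)}$ by at most $|q|$. By \eqref{gd},
\begin{equation}\label{diag}
A(q,q)^{1/2}\ge a^{1/2}-\beta^{1/2}|q| .
\end{equation}

Take next a horizontal strip. Its transfer operator is positive, because the Gaussian kernel is positive definite. The centered column observable $\sum_{x_2}e^{ip_2x_2}\nabla_2\f_x$ therefore has covariance $\sum_iw_it_i^{|n|}$ at distance $n$, with $w_i\ge0$ and $0\le t_i<1$. With $\lambda_j=2-2\cos p_j$, its spectral density is
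\[
\sum_i\frac{w_i(1-t_i^2)}{(1-t_i)^2+t_i\lambda_1}.
\]
The reciprocal of this sum is concave in $\lambda_1$, being a harmonic sum of positive affine functions. Since $S(p;e_2)=A(p)\lambda_2/\lambda(p)$, the function $\lambda(p)/A(p)$ is concave in $\lambda_1$ at fixed $p_2\ne0$.

By symmetry assume $\lambda_1\le\lambda_2$. Let $p'=(p_1',p_2)$ with $\lambda_1'=2\lambda_2-\lambda_1$. Concavity, \eqref{diag} and the upper bound at $p'$ give
\[
\frac{\lambda(p)}{A(p)}\le\frac{4\lambda_2}{A(p_2,p_2)}-\frac{3\lambda_2-\lambda_1}{A(p')}\le\frac{\lambda(p)}a\,(1+o(1)).\qedhere
\]
\end{proof}

\subsection{Gaussian limit}
The energy of a macroscopic sequence concentrates at $p=0$. So \eqref{spectral} and Lemma \ref{longwave} give the first formula of \eqref{clt}. The lower bound in the second formula follows from $M\ge e^{V/2}$.

For the upper bound write $\f(f_n)=\nabla\f(g_n)$, where $g_n=\nabla(-\Delta)^{-1}f_n$. Then $\|g_n\|_2^2=\cE(f_n)$ and $\|\nabla g_n\|_2=\|f_n\|_2\to0$, whence $\|g_n\|_\infty\to0$. Pave $\Z^2$ with blocks of a fixed side $\ell$, and let $v_B\in\R^2$ be the average of $g_n$ over $B$. Let $\bar g_n$ equal $v_B$ on the edges inside $B$, and $0$ on the edges between blocks. Then $\|g_n-\bar g_n\|_2^2\le C/\ell+o(1)$. Delete the edges between blocks and expand in $v_B$. For fixed $\gamma>1$ this gives
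\[
\ln\la e^{\gamma\nabla\f(\bar g_n)}\ra\le\Big(\frac{\gamma^2a_\ell}2+o(1)\Big)\sum_B\ell^2|v_B|^2\le\frac{\gamma^2a_\ell}2\cE(f_n)+o(1).
\]
Use H\"older's inequality, with \eqref{gd} for $g_n-\bar g_n$. Letting $n\to\infty$, $\ell\to\infty$ and $\gamma\downarrow1$ proves \eqref{clt}.

\subsection{Dependence on the temperature}
Each $a_\ell$ is continuous and nondecreasing in $\beta$. By \eqref{inf}, $a$ is upper semicontinuous, hence right continuous. Let $X=\f(u^E-u^W)=\ell^{-1}\sum_{e\parallel e_1}\nabla_e\f$. Lemma \ref{ineq}b and the Cauchy--Schwarz inequality give
\[
-\partial_\tau a_\ell=\frac12\sum_e\Cov(X^2,(\nabla_e\f)^2)\ge\sum_{e\parallel e_1}\Cov(X,\nabla_e\f)^2\ge a_\ell^2 .
\]
So $1/a_\ell-\tau$ is nondecreasing in $\tau$. This gives strict monotonicity of $a$ where it is positive, and completes the proof of Theorem \ref{t:eff}.

We record two consequences.

\begin{lemma}\label{conseq}
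\begin{enumerate}[a.]
\item Let $a>0$. Let $f_\ell$ be a fixed linear combination, of integer charge $k\neq0$, of uniform probabilities on squares and segments dilated by $\ell$. Then $F(f_\ell)\to0$. The same holds in any free domains containing the supports.
\item Let $a=0$. Then $V_B(u^\sigma-u_B)\to0$ for each side $\sigma$. Also $V_{B\cup B'}(u_B-u_{B'})\to0$ if $B,B'$ are adjacent blocks.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f_\ell'$ be the translate of $f_\ell$ by $n\ell e_1$, with $n$ large. The difference is macroscopic, with energy at least $c\ln n$. By \eqref{rsd} and \eqref{clt}, $F(f_\ell)^4\le F(f_\ell-f'_\ell)\le n^{-ca}+o(1)$. As $n$ is arbitrary and $F_D\le F$, part a.\ follows.

Each variable in part b.\ is $\nabla\f(g)$, where $g=O(\ell^{-1})$ and the increments of $g$ are $O(\ell^{-2})$. Decompose into blocks of a fixed side $\ell_0$ as above. The limit superior of the variance is at most $C(a_{\ell_0}+1/\ell_0)$, and $\ell_0$ is arbitrary.
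\end{proof}

\section{Gluing of blocks}
In this section we prove Theorem \ref{t:gap}. From now on the sides of blocks are powers of two. Let $u^\partial$ be the mean of the four $u^\sigma$, and let $y_\ell=F_B(u^\partial)\in(0,1]$. This number plays the role of the activity at scale $\ell$.

\subsection{A lower bound on the effective activity}
A neutral combination of the $u^\sigma$ has the form
\[
g=\alpha_1(u^E-u^W)+\alpha_2(u^N-u^S)+\alpha_3(u^E+u^W-u^N-u^S).
\]
By symmetry and \eqref{gd},
\begin{equation}\label{cell}
V_B(g)\le a_\ell(\alpha_1^2+\alpha_2^2)+C\alpha_3^2 .
\end{equation}
The convex function $\ln F_B(u^\partial+g)+V_B(g)/2$ is invariant under the symmetries of the square. Their only common fixed point is $g=0$, so the minimum is there:
\begin{equation}\label{cell2}
F_B(u^\partial+g)\ge y_\ell\,e^{-V_B(g)/2}.
\end{equation}

Divide a block of side $L\ell$ into $L^2$ blocks $B_i$. Fix $K\ge1$ and $v\ge0$, and let $\ell\ge K\beta$. We move the free measure down in the order in two steps.

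First, replace the $\ell$ edges between two adjacent blocks by the single term $K\f(u^\sigma-u^{\sigma'})^2$ in $Q$, where $\sigma,\sigma'$ are the facing sides. This lowers $Q$, by the Cauchy--Schwarz inequality. Second, in these terms and in the observable, replace $\f$ on $B_i$ by $\f+\theta_i$, and add $\sum\theta_i^2/v$ to $Q$. The previous measure is the case $v=0$.

Write each coupling as a Gaussian Fourier integral, and sum over the relative $2\pi$ shifts of the blocks by Poisson's formula. We obtain
\begin{equation}\label{glue}
y_{L\ell}\ge\frac{\sum_{k:\,\sum k_i=1}I_k}{\sum_{k:\,\sum k_i=0}I_k},\qquad
I_k=e^{-v|k|^2/2}\int e^{-|\xi|^2/2K}\prod_iF_B(\xi_i)\,d\xi .
\end{equation}
Here $k\in\Z^{L^2}$ and $\xi_i=\sum_\sigma\xi_{i,\sigma}u^\sigma$, where $\xi_{i,\sigma}$ is the flux of $\xi$ out of $B_i$ through the side $\sigma$. Fluxes through facing sides are opposite. The total flux out of $B_i$ is $k_i$, and each of the $4L$ external sides carries $\sum k_i/4L$. The norms are Euclidean, and $|\xi|^2$ counts each internal interface once. All the domains of integration are translates of the one for $k=0$, with the same Lebesgue measure.

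Take $k=\delta_i$ and an admissible flow $\xi^0$. Write $\xi=\xi^0+\zeta$, pair $\zeta$ with $-\zeta$, and bound the arithmetic mean of the two integrands by their geometric mean. By \eqref{rsd}, $F_B\ge e^{-V_B/2}$ and \eqref{cell2},
\[
\frac{I_{\delta_i}}{I_0}\ge e^{-v/2}\,y_\ell\,\exp\Big\{-\frac{|\xi^0|^2}{2K}-\frac12\sum_jV_B(\xi^0_j-\delta_{ij}u^\partial)\Big\}.
\]
To choose $\xi^0$, view the blocks as unit squares, and suppose the center $x_i$ is at distance at least $L/4$ from the boundary. Use the fluxes of the vector field
\[
\frac{x-x_i}{2\pi|x-x_i|^2}+\nabla^\perp\Psi,
\]
where $\Psi$ is chosen to make the outgoing flux uniform along the boundary. The required boundary values of $\Psi$ have Lipschitz constant $C/L$, and we extend them with the same constant.

In a block at Euclidean distance $d\ge1$ from $x_i$, the vector $(\alpha_1,\alpha_2)$ has length $1/2\pi d+O(d^{-2}+L^{-1})$, and $\alpha_3=O(d^{-2}+L^{-1})$. By \eqref{cell} the sum of the variances is at most $\frac{a_\ell}{2\pi}\ln L+C$. Likewise $|\xi^0|^2\le\frac1{2\pi}\ln L+C$. Summing over $i$,
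\begin{equation}\label{growth}
y_{L\ell}\ge c\,e^{-v/2}L^{2-(a_\ell+1/K)/4\pi}\,\frac{y_\ell}{\Xi_\ell},\qquad \Xi_\ell=\sum_{k:\,\sum k_i=0}\frac{I_k}{I_0},
\end{equation}
with $c$ independent of $L,K,v,\ell$.

\subsection{Case $a>0$}
Take $v=0$. At fixed $L$ and $K$, $I_0$ is bounded below. By Lemma \ref{conseq}a and dominated convergence, $\Xi_\ell\to1$. If $a<8\pi$, we can choose $K$, and then $L$, so that \eqref{growth} gives $y_{L\ell}\ge2y_\ell$ for all large $\ell$. This contradicts $0<y_\ell\le1$.

\subsection{Case $a=0$}
Let $\hat q_\ell(k)=F_B(ku^\partial)$. By Lemma \ref{conseq}b, $F_B(\xi_i)-\hat q_\ell(k_i)\to0$.

Suppose that $y_\ell\to0$. Take $K=1$ and $v=\ln L$. Dominated convergence gives
\[
\Xi_\ell\le\Big(\sum_{k\in\Z}L^{-k^2/2}\hat q_\ell(k)\Big)^{L^2}+o(1)\le(1+4L^{-2})^{L^2}+o(1)\le C .
\]
For large $L$, \eqref{growth} again gives $y_{L\ell}\ge2y_\ell$ for all large $\ell$, which is impossible.

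So along a subsequence $\hat q_\ell\to\hat q$, with $\hat q(1)>0$. The function $q(\theta)=\sum_ke^{-k^2/2}\hat q(k)e^{ik\theta}$ is continuous and nonnegative. Since $\hat q\ge0$ and $\hat q(1)>0$, it attains its maximum on the circle only at $\theta=0$. Take $v=1$ in \eqref{glue}, let $\ell\to\infty$ along the subsequence, and then let $K\to\infty$. This gives
\[
\limsup_\ell y_\ell\ge\frac{\int q(\theta)^{L^2}\cos\theta\,d\theta}{\int q(\theta)^{L^2}\,d\theta}.
\]
The right side tends to $1$ as $L\to\infty$. By Lemma \ref{conseq}b, $b_\ell=1-y_\ell+o(1)$. Theorem \ref{t:gap} is proved.

\section{Level clusters}
Let $U_e$ be independent uniform variables on $[0,1]$, and let $s\in\pi\Z$. An edge $e=xy$ is \emph{open at level $s$} if
\[
U_e<1-\exp\{-2\tau[(\f_x-s)(\f_y-s)]_+\}.
\]
Each open cluster lies above $s$ or below $s$. The clusters above $s$ shrink as $s$ increases. We write $\omega$ for the set of open edges and $\con$ for connection; the level is $0$ unless stated otherwise. This is the Edwards--Sokal coupling for the signs of $\f-s$. For its use with random surfaces see \citep{Sh05,Lu16}, and for part c.\ below see \citep{LO24}.

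\begin{lemma}\label{clusters}
On a finite domain, multiply the free or Dirichlet weight by $\exp\{\sum_x(h_x\f_x-t_x\f_x^2/2)\}$, with $t_x\ge0$.
\begin{enumerate}[a.]
\item If $h=0$, then given $(|\f|,\omega)$ the signs of the clusters are independent and symmetric. For the free weight with $t=h=0$, the same holds for $\f-s$ at every level $s$.
\item Let $\cC$ be the union of the clusters that meet a given set, and $D$ its complement. If $h=0$, then given $\cC$ and the field on it, the law of the field on $D$ is a mixture of measures $\succeq\mu_D^0$. They are obtained from $\mu_D^0$ by adding nonnegative multiples of the $\f_x^2$ to $Q$.
\item Suppose the measure is finite and $h\ge0$. Then $(|\f|,\omega)$ is positively associated. Its law is stochastically increasing in $h$ and decreasing in $t$, and
\[
\la\f_x\f_y\ra\ge\la|\f_x\f_y|\,1_{x\con y}\ra .
\]
By symmetry, the same holds for $h\le0$ with $|h|$ in place of $h$.
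\end{enumerate}
\end{lemma}
\begin{proof}
A closed edge has weight $e^{-\tau(|\f_x|+|\f_y|)^2/2}$. An open edge forces equal signs, and otherwise its weight depends only on absolute values. This gives part a.

All edges from $D$ to $\cC$ are closed. As a function of $\f_x$, $x\in D$, such an edge contributes the Dirichlet factor $e^{-\tau\f_x^2/2}$ times $e^{-\tau|\f_y||\f_x|}$. The last factor is a mixture of functions $e^{-t\f_x^2/2}$ with $t\ge0$. This gives part b.

The density of $|\f|$ is a product of one-site factors and an Ising partition function, with couplings $\tau|\f_x\f_y|$ and fields $h_x|\f_x|$. By Griffiths' inequalities, the logarithm of this partition function has nonnegative mixed derivatives in $|\f_x|,|\f_y|$ for $x\neq y$, and in $|\f_x|,h_y$. The FKG and Holley inequalities give association and monotonicity for $|\f|$. Given $|\f|$, $\omega$ is an FK--Ising configuration, with a ghost vertex for the field. It is associated and increasing in the couplings \citep{Gr06}, and the signs of distinct clusters have nonnegative product expectation. Part c.\ follows.
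\end{proof}

Part b.\ holds in infinite volume when $D$ is finite, by the Gibbs property. We will also use the following crossing theorem.

\begin{theorem}[{\citet[Theorem 1]{KST23}}]\label{rsw}
For every $\alpha\ge1$ there is an increasing homeomorphism $\psi_\alpha$ of $[0,1]$ with the following property. Consider a positively associated bond percolation on $\Z^2$, invariant under all lattice symmetries. If $[-n,n]\times[-\alpha n,\alpha n]$ is crossed horizontally with probability $p$, then $[-\alpha n,\alpha n]\times[-n,n]$ is crossed horizontally with probability at least $\psi_\alpha(p)$.
\end{theorem}

For a block $B$ of a paving, $B^*$ denotes the union of $B$ and the eight blocks around it.

\section{Plasma phase}\label{s:plasma}
In this section $a=0$, and we prove Theorem \ref{t:plasma}. The \emph{mass} of a set of sites is the sum of $|\f_x|$ over it. We show that the sum of the field over a block of side $r$ fluctuates by $O(r)$, while a cluster that crosses the block has mass much larger than $r$. Since the sign of a cluster can be reversed, crossings must be rare.

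\subsection{Fluctuations of block averages}
Let $d_B$ be the distance from $\bar\f_B$ to $2\pi\Z$.

\begin{lemma}\label{product}
Let $B_1,\dots,B_n$ be disjoint blocks of side $\ell$. In any free or Dirichlet domain containing them,
\[
\PP(d_{B_i}>\delta\text{ for all }i)\le(Cb_\ell/\delta^2)^n,
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $G(\theta)=e^{(\cos\theta-1)/b_\ell}\le1$. Jensen's inequality gives $\la G(\bar\f_B)\ra_B\ge e^{-1}$. Delete all edges outside the blocks. By Lemma \ref{ineq}d,
\[
\Big\la\prod_iG(\bar\f_{B_i}-\theta_i)\Big\ra\le e^n\prod_i\la G(\bar\f_B-\theta_i)\ra_B .
\]
Integrate over $\delta/2<|\theta_i|\le\pi$ and divide by $(\int G)^n$. A variable on $[-\pi,\pi]$ with density proportional to $G$ has second moment at most $Cb_\ell$, and so does $d_B$ under $\mu_B$. By Chebyshev's inequality the right side becomes at most $(Cb_\ell/\delta^2)^n$. We may assume that $b_\ell/\delta^2$ is small. Then the left side is at least $2^{-n}$ times the probability in the statement.
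\end{proof}

Let $X_\ell=\bar\f_B-\bar\f_{B'}$ for two adjacent blocks, and $w_\ell=\la\cosh X_\ell\ra_{B\cup B'}-1$. By Lemma \ref{conseq}b and \eqref{gd},
\begin{equation}\label{domino}
\la\cosh\gamma X_\ell\ra_{B\cup B'}\to1\qquad\text{for every fixed }\gamma .
\end{equation}

\begin{lemma}\label{decay}
There is $C_0$ such that $b_\ell\le C_0\ell^{-2}$.
\end{lemma}
\begin{proof}
Divide $B\cup B'$ into blocks of side $\ell/n$. Then $X_\ell$ is a sum of fewer than $2n^2$ translates of $X_{\ell/n}$, with coefficients in $[0,1/n]$. They form two families, each with disjoint supports. Apply the Cauchy--Schwarz inequality to the two families, decouple each one by Lemma \ref{ineq}a, and use $\cosh(tx)-1\le t^2(\cosh x-1)$ for $|t|\le1$. For $0\le\gamma\le n/2$ we get $\la\cosh\gamma X_\ell\ra\le\exp(4\gamma^2w_{\ell/n})$, in every free domain containing $B\cup B'$.

Let $T_\ell(\delta)$ be the supremum of $\la\cosh X_\ell\,;|X_\ell|>\delta\ra$ over these domains. For $\delta\le1/10$ and $1/\delta\le\gamma\le n/2$ it follows that
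\begin{equation}\label{tail}
T_\ell(\delta)\le Ce^{-\gamma\delta/2}\big(e^{4\gamma^2w_{\ell/n}}-1\big).
\end{equation}

Let $\hat B$ be a block of side $2\ell$. Cutting it into quarters gives $\la1-\cos4d_{\hat B}\ra_{\hat B}\le4b_\ell$. If $d_{\hat B}\le3\delta$, then $1-\cos d_{\hat B}\le\frac1{16}(1+C\delta^2)(1-\cos4d_{\hat B})$. If $d_{\hat B}>3\delta$, then either the averages of two adjacent quarters differ by more than $\delta$, or all four quarters have $d_B>\delta$. Also, $|X_\ell|\le\delta$ implies $|X_\ell|\le d_B+d_{B'}$. With Lemma \ref{product}, these observations give
\begin{equation}\label{rec}
b_{2\ell}\le\frac{1+C\delta^2}4\,b_\ell+C\frac{b_\ell^4}{\delta^8}+CT_\ell(\delta),\qquad w_\ell\le Cb_\ell+T_\ell(\delta).
\end{equation}

We use \eqref{rec} twice. First fix a small $\delta$ and a large $n$, and take $\gamma=n/2$. By \eqref{domino} and \eqref{tail}, for large $\ell$ we have $T_\ell\le\e_nw_{\ell/n}\to0$, where $\e_n=Cn^2e^{-n\delta/4}$. Since $\liminf b_\ell=0$, \eqref{rec} implies $b_\ell\to0$. So for large $\ell$,
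\[
b_{2\ell}\le\tfrac13b_\ell+C\e_nw_{\ell/n},\qquad w_\ell\le Cb_\ell+\e_nw_{\ell/n}.
\]
If $n\e_n$ is small enough, induction gives $b_\ell+w_\ell\le C/\ell$.

Now take $\delta=\ell^{-1/20}$, $\gamma=\ell^{1/4}$ and $n$ of order $\ell^{1/2}$. Then $T_\ell\le C\exp(-\ell^{1/5}/2)$, and \eqref{rec} becomes
\[
(2\ell)^2b_{2\ell}\le(1+C\ell^{-1/10})\,\ell^2b_\ell+C\ell^{-1}.
\]
The errors are summable over powers of two, so $\ell^2b_\ell$ is bounded.
\end{proof}

\subsection{Mass of a crossing cluster}
\begin{lemma}\label{thin}
Fix $K$, any field $\f$, and a block $B$ of side $r$. The probability that some cluster of $\omega$ restricted to $B^*$ joins $B$ to the boundary of $B^*$ and has mass at most $Kr$ is at most
$4r^2(1-e^{-32\tau K^2})^{r/2}$.
\end{lemma}
\begin{proof}
Fix the starting site $x\in B$ and the side reached, say the right one. Number the columns so that $x$ is in column $0$. Let $\cC_j$ be the cluster of $x$ in the columns of $B^*$ up to $j$, and let $m_j$ be its mass in column $j$. On the event in question, $m_j>0$ for $0\le j\le r$ and $\sum m_j\le Kr$. So for at least $r/2$ values of $j<r$, both $m_j$ and $m_{j+1}$ are at most $4K$.

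Reveal the edges column by column. At step $j$, look first at the edges from $\cC_j$ to those sites of column $j+1$ where $|\f|>4K$. Call $j$ a trial if all these edges are closed and $m_j\le4K$. At a trial, the remaining edges from $\cC_j$ to column $j+1$ are all closed with conditional probability at least $e^{-32\tau K^2}$. In that case the cluster stops. The event requires at least $r/2$ trials at which it does not stop.
\end{proof}

\subsection{Peierls argument}
\begin{lemma}\label{peierls}
There is $r$ such that, for all squares $D$ paved by blocks of side $r$,
\[
\mu_D^0(\text{the cluster of $x$ has diameter at least }n)\le Ce^{-cn}.
\]
The bound is uniform in $x$, in $D$, and for $\beta$ in a compact subset of $(0,\beta_0]$.
\end{lemma}
\begin{proof}
Extend the paving to $\Z^2$, with $\f=0$ outside $D$. Set $\sigma_B^2=\EE[\bar\f_B^2\mid|\f|,\omega]$. By Lemma \ref{clusters}a, $r^4\sigma_B^2$ is the sum of the squared masses in $B$ of all the clusters. Let $r\ge4K$. Call $B$ \emph{light} if $\sigma_B<K/r$, and \emph{heavy} if $\sigma_B>1/2$. Call $B$ \emph{bad} in each of these cases:
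\begin{enumerate}[(i)]
\item $B$ is neither light nor heavy;
\item $B$ is heavy and shares a side with a light block $B'$;
\item the event of Lemma \ref{thin} occurs, with $9K$ in place of $K$.
\end{enumerate}
We claim that any $m$ given blocks with disjoint $B^*$ are all bad with probability at most $\e^m$, where $\e$ is arbitrarily small if $K$, and then $r$, are large. It is enough to treat each type separately. For type (iii), condition on $\f$ and use Lemma \ref{thin}.

For the other two types, condition on $(|\f|,\omega)$. A sum with independent symmetric signs exceeds half its standard deviation, in absolute value, with probability at least $3/16$, by the Paley--Zygmund inequality. In case (i), $|\bar\f_B|>\pi$ has conditional probability less than $1/16$. Hence $d_B>K/2r$ has conditional probability at least $1/8$. In case (ii), $|\bar\f_B-\bar\f_{B'}|>1/8$ has conditional probability at least $1/8$.

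If $m$ events each have probability at least $1/8$, then at least $m/16$ of them occur with probability at least $1/16$. So Lemmas \ref{product} and \ref{decay} bound the probability of type (i) by $16\cdot2^m(CC_0/K^2)^{m/16}$. For type (ii), sum over the choices of neighbors and signs, and use the exponential Chebyshev inequality with Lemma \ref{ineq}a. This gives the bound $C^m(e^{-\gamma/8}\la\cosh\gamma X_r\ra_{B\cup B'})^{m/16}$, which is small by \eqref{domino}. Blocks outside $D$ are allowed here, since $\mu_D^0$ lies above the free measure of any larger square. The claim follows. It is uniform in $\beta$, because $b_r$ and $\la\cosh\gamma X_r\ra_{B\cup B'}$ increase with $\beta$.

Consider an open path from $x$ of diameter at least $n/2\ge5r$. Take the union of the $B^*$ over the blocks $B$ that it meets. Add every side-connected component of heavy blocks that meets this union. Call the result $\mathcal W$. It is connected, and it is finite because blocks outside $D$ are light.

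Let $B_1\subset\mathcal W$ share a side with a block $B_2\not\subset\mathcal W$. If $B_1$ is heavy, then $B_2$ is not, so one of them is bad. Otherwise $B_1\subset B^*$ for some $B$ met by the path, and then $B^*$ contains a bad block. Indeed, if it contained none of type (i) or (ii), its nine blocks would all be light, and $B$ would be of type (iii).

The outer boundary of $\mathcal W$ is therefore a $*$-connected set of $m\ge cn/r$ blocks, each within two blocks of a bad one. It lies within $m$ blocks of $x$. There are at most $C^m$ ways to choose it together with $cm$ of these bad blocks having disjoint $B^*$. For small $\e$, summing $C^m\e^{cm}$ over $m$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t:plasma}}
Let $D(f)$ be the $n$-neighborhood of $\supp f$. In a large Dirichlet square, condition on the clusters that meet the complement of $D(f)$. Lemmas \ref{clusters}b and \ref{peierls} give
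\begin{equation}\label{mix}
0\le F^0_{D(f)}(f)-F^0(f)\le C|\supp f|\,e^{-cn}.
\end{equation}
So $F^0(tf)$ is continuous in $t$, and in $\beta<\beta_0$. Continuity at $t=0$ and $F^0(2f)\ge F^0(f)^4$ imply $F^0>0$.

Take $n=\lfloor d/3\rfloor$, with $d$ large. Setting $\f=0$ outside $D(f)\cup D(g)$ gives
\[
F^0(f\pm g)\le F^0_{D(f)}(f)F^0_{D(g)}(g).
\]
On the other hand, \eqref{rsd} gives $F^0(f+g)+F^0(f-g)\ge2F^0(f)F^0(g)$. With \eqref{mix}, these inequalities prove the clustering bound.

It remains to compare $F$ and $F^0$. The ratio of the Dirichlet and free partition functions of a square is the density at the origin of the field on its boundary. This is at least $c^{|\partial D|}$ by \eqref{dens}. It is at most $C^{|\partial D|}$, because one-site conditional densities are bounded. The derivative in $\tau$ of its logarithm is the difference of the two expectations of $\frac12\sum_e(\nabla_e\f)^2$. Integrate over $\tau$, divide by $|D|$, and let $D\uparrow\Z^2$. For almost every $\beta$, the nonnegative form $V-V^0$ vanishes on every nearest neighbor difference, and hence on all neutral functions. Lemma \ref{ineq}c gives $F=F^0$ on neutral functions at these $\beta$.

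For any other $\beta<\beta_0$, take such values $\beta'\downarrow\beta$. For neutral $f$,
\[
F_\beta(f)\ge F_{\beta'}(f)=F^0_{\beta'}(f)\longrightarrow F^0_\beta(f).
\]
The reverse inequality always holds. \qed

\section{Dipole phase}
In this section $a>0$, and we prove Theorem \ref{t:dipole}. By \eqref{clt}, $(\f_x-\f_0)/\sqrt{\ln|x|}$ has a nondegenerate Gaussian limit. So for every fixed $R$,
\begin{equation}\label{spread}
\mu(|\f_x-\f_0|\le R)\to0\qquad(|x|\to\infty).
\end{equation}

\subsection{Reflection principle}
Let $s_x=2\pi\lfloor\f_x/2\pi\rfloor$, and choose the representative of the field with $s_0=0$. Let $p(\f_0,t)$ be the joint density of $(\f_0,\f_x)$. In finite volume, reflect the cluster of $x$ at level $s\in\pi\Z$ whenever it does not contain $0$. By Lemma \ref{clusters}a this preserves the measure. Passing to the limit, for $t$ on the same side of $s$ as $\f_0$,
\begin{equation}\label{reflect}
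p(\f_0,t)-p(\f_0,2s-t)\ge p(\f_0,t\,;\ 0\con x\text{ at level }s)\ge0 .
\end{equation}
Take $s=0$ and integrate. Since $\f_x-\f_0$ is symmetric,
\begin{equation}\label{connect}
\mu(0\con x\text{ at level }s_0)\le\mu(\f_x>0)-\mu(\f_x<0)\le\mu(|\f_x-\f_0|\le2\pi)\to0 .
\end{equation}

Two successive reflections in \eqref{reflect} give $p(\f_0,t)\ge p(\f_0,t+2\pi)$ for $t\ge2\pi$, and $p(\f_0,t)\ge p(\f_0,t-2\pi)$ for $t\le0$. By telescoping, the $L^1$ distance between $p$ and its translate by $2\pi$ in $t$ is at most $C\mu(|\f_x-\f_0|\le6\pi)$. By \eqref{spread},
\begin{equation}\label{noscreen}
|1-e^{2\pi i\eta}|\,F(\eta\delta_0-\eta\delta_x)\to0 .
\end{equation}

\subsection{Infinite volume limit}
\begin{lemma}\label{finite}
Under $\mu$, almost surely all clusters at all levels in $2\pi\Z$ are finite.
\end{lemma}
\begin{proof}
By symmetry we consider only clusters above their level. We first show, following \citet{BK89}, that each level has at most two infinite ones. Otherwise, for some block $B\ni0$, with positive probability the configuration outside $B$ has three infinite clusters at a common level adjacent to $B$. Resample the field in $B$ and the edges that meet $B$. With positive probability $B$ is then a trifurcation at level $s_0$: it lies in one cluster, and its removal leaves at least three infinite components.

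By translation invariance, a square of side $n$ contains on average $cn^2$ disjoint trifurcations, each at a level $s_x$ with $x$ in the square. At a single level there are at most $Cn$ of them. By \eqref{gd}, the expected number of distinct values of $s_x$ in the square is $O(\ln n)$. This is a contradiction.

Suppose now that infinite clusters exist with positive probability. On the invariant event that they have a highest level $s^*$, the field $\f_x-s^*$ is stationary. By \eqref{spread} this event has probability zero. So there are infinite clusters at all levels. By K\"onig's lemma there is a nested sequence $(\cC_s)_{s\in2\pi\Z}$ of them, which we call a spine. There are at most two spines, since three would be distinct at some high level.

Call $x$ good if $x\in\cC_{s_x}$ for some spine. We claim that $\vartheta=\mu(0\text{ is good})>0$. Deleting the origin splits each cluster into finitely many pieces, so a spine survives. The site $e_1$ belongs to it at all sufficiently low levels. Given the configuration off the origin, with positive probability $s_0$ is such a level and the edge from $0$ to $e_1$ is open at it. This proves the claim.

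Among any $n\ge6/\vartheta$ sites, at least three are good with probability at least $\vartheta/2$. Two of these belong to the same spine, so they are connected at the lower of their two levels. Keep $n$ fixed and move the sites apart. This contradicts \eqref{connect}.
\end{proof}

Let $f$ be neutral, and consider the probability measure proportional to $e^{-\e\f_0^2}\tilde\mu$. By Lemma \ref{finite}, with probability tending to one as $n\to\infty$, $\supp f$ is not connected to $\{|x|\ge n\}$. Condition on the clusters that meet $\{|x|\ge n\}$. On this event, Lemma \ref{clusters}b shows that the conditional expectation of $\cos\f(f)$ is at least $F^0(f)$. Letting $n\to\infty$ and then $\e\to0$ gives $F(f)\ge F^0(f)$. So \eqref{sandwich} applies, and \eqref{noscreen} shows that $\rho_\eta(x)\to0$ for $\eta\notin\Z$.

\subsection{Lower bound}
Let $m$ be an integer nearest to $\eta$, and let $V_x=V(\delta_0-\delta_x)=(a/\pi+o(1))\ln|x|$. Deleting all edges gives $\rho_m(x)\ge F_{\{0\}}(m\delta_0)^2>0$. Also $|\partial_\eta\rho_\eta(x)|\le V_x^{1/2}$. The function $\ln\rho_\eta(x)+\eta^2V_x/2$ is convex in $\eta$, so it lies above its tangent at $m$. Hence
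\[
\ln\rho_\eta(x)\ge-\tfrac12\|\eta\|^2V_x-C_m(1+V_x^{1/2}).
\]
This completes the proof of Theorem \ref{t:dipole}.

\section{Critical exponents}\label{s:exp}
In this section we prove Theorem \ref{t:upper}. Let $L\ge32$ be a power of two. Let $\pi_\ell$ be the probability measure given by the weight \eqref{weight} and the constraints
\[
\f=2\pi j\ \text{ on }\{|x|\le\ell\},\qquad\f=0\ \text{ on }\{|x|\ge L\ell\},
\]
where $j$ is summed over $\Z$.

\begin{lemma}\label{annulus}
There is $C$, independent of $L$, such that for large $L$, along powers of two,
\[
\limsup_{\ell\to\infty}\pi_\ell(\cos2\pi\eta j)\le CL^{-a\|\eta\|^2/4\pi}.
\]
\end{lemma}

The lemma implies the theorem. Fix a large $\ell_0$, and let $m$ be the largest integer with $L^m\ell_0\le|x|/4$. Around each probe, constrain $\f$ to be a constant in $2\pi\Z$ on the square of radius $\ell_0$, and on each square contour of radius $L^i\ell_0$, $i<m$. Set $\f=0$ at distance at least $L^m\ell_0$ from both probes. This increases $F$. The differences between successive constants become independent, so
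\[
\rho_\eta(x)\le\prod_{i<m}\pi_{L^i\ell_0}(\cos2\pi\eta j)^2\le\big(2CL^{-a\|\eta\|^2/4\pi}\big)^{2m}.
\]
Since $L$ is arbitrary, Theorem \ref{t:upper} follows.

The constraints in $\pi_\ell$ are microscopic, so \eqref{clt} says nothing about them. We replace them by weak quadratic potentials on two regions, whose effect can be computed from \eqref{clt}. We then show that these potentials prevent clusters from crossing the regions, which restores the constraints.

We will use the Poincar\'e inequality: for a block $B$ of side $\varrho$,
\begin{equation}\label{poincare}
\varrho^2\bar\f_B^2\le\sum_{x\in B}\f_x^2\le\varrho^2\bar\f_B^2+C\varrho^2\sum_{e\subset B}(\nabla_e\f)^2 .
\end{equation}

\subsection{The massive measure}
Let $\mu^t$ be the monotone infinite volume limit of the measures $\mu_D^t\propto e^{-t\sum\f_x^2/2}\tilde\mu_D$. It is invariant under all lattice symmetries. Fix $\beta'<\beta$ with $a(\beta')>0$.

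\begin{lemma}\label{massive}
For small $t$, and whenever $\f(f)=\nabla\f(g)$ with $g$ finitely supported,
\[
V^t(f)\ge V_{\beta'}(f)-Ct\|g\|_1^2 .
\]
\end{lemma}
\begin{proof}
Fix $\tau<\tau_1<\tau_2=1/\beta'$. Choose $\varrho$ of order $t^{-1/2}$, such that $Ct\varrho^2\le\tau_1-\tau$ for the constant in \eqref{poincare}. Pave a large square $D$ with blocks of side $\varrho$, and set $\Theta=\exp\{-\frac12t\varrho^2\sum_B\bar\f_B^2\}$. For $\tau'\in[\tau_1,\tau_2]$ let $\nu_{\tau'}\propto\Theta\tilde\mu_{D,\tau'}$. Both $\mu_D^t$ and $\mu_{D,\tau'}$ are $\preceq\nu_{\tau'}$.

The form $\Gamma=V_{D,\tau'}-V_{\nu_{\tau'}}$ is therefore nonnegative, and
\[
\partial_{\tau'}\ln\tilde\mu_{D,\tau'}(\Theta)=\frac12\sum_{xy\subset D}\Gamma(\delta_x-\delta_y).
\]
We have $\tilde\mu_{D,\tau'}(\Theta)\le C$. By \eqref{dens} with Gaussian noise, $\tilde\mu_{D,\tau'}(\Theta)\ge e^{-Ct|D|}$. So for some $\tau'$ the sum above is at most $Ct|D|$.

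By the Cauchy--Schwarz inequality, the sum of $\Gamma$ over the translates of $f$, with $g$ staying inside $D$, is then at most $Ct|D|\,\|g\|_1^2$. For each translate, $V_D^t\ge V_{\nu_{\tau'}}\ge V_{\beta'}-\Gamma$. Average over the translates and let $D\uparrow\Z^2$.
\end{proof}

Let $B$ be a block of side $r$, let $B_k=B+kre_1$, and take $t=(Kr)^{-2}$. Covariances in $\mu^t$ are nonnegative. By Lemma \ref{massive}, \eqref{clt} and \eqref{gd}, for large $r$,
\[
2\la\bar\f_B\bar\f_{B_2}\ra^t\ge V^t(u_B-u_{B_K})-V^t(u_B-u_{B_2})\ge c\ln K-C .
\]
Here we used the flow along horizontal paths, which has $\|g\|_1=Kr$. Fix $K$ so that the right side is at least $2$. From now on $t=(Kr)^{-2}$.

\begin{lemma}\label{crossing}
Let $R$ be a finite union of blocks of side $r$. Let $h$ be supported in $R$ and of constant sign, and let $\nu\propto\exp\{\sum_{x\in R}(h_x\f_x-t\f_x^2/2)\}\tilde\mu$. If $r$ is large, then for blocks $B,B'\subset R$ with $B^*\cap B'^*=\emptyset$,
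\[
\nu(B\con B')\le C\,\nu(\bar\f_B\bar\f_{B'}),
\]
where $C$ does not depend on $r,R,h$.
\end{lemma}
\begin{proof}
Let $Y_B=r^{-2}\sum_{x\in B}\f_x1_{x\con\partial B^*}$, and let $Y_B^+$ be the same sum with $|\f_x|$. Under $\mu^t$, $Y_B$ is obtained from $\bar\f_B$ by averaging over the signs of the clusters that do not reach $\partial B^*$. So $\la Y_B\bar\f_{B_2}\ra^t\ge1$. By comparison with independent Gaussians of variance $1/t$, the fourth moments of $\bar\f_B$ and $Y_B$ are bounded. The Paley--Zygmund inequality gives $\mu^t(Y_B^+\ge c)\ge c$.

In particular, an $r\times3r$ rectangle is crossed in the short direction with probability at least $c$. By Theorem \ref{rsw} and association, with probability at least $c$ there is an open circuit in $B^*\setminus B$ around $B$. Let $\mathcal A_B$ be the increasing event that there is such a circuit and $Y_B^+\ge c$. By Lemma \ref{clusters}c, applied in finite volume, $\nu(\mathcal A_B)\ge\mu^t(\mathcal A_B)\ge c$.

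On $\mathcal A_B\cap\mathcal A_{B'}\cap\{B\con B'\}$, all sites counted in $Y^+_B$ and $Y^+_{B'}$ lie in one cluster. Using Lemma \ref{clusters}c again,
\[
\nu(\bar\f_B\bar\f_{B'})\ge c\,\nu(\mathcal A_B\cap\mathcal A_{B'}\cap\{B\con B'\})\ge c\,\nu(B\con B').\qedhere
\]
\end{proof}

\subsection{Two massive regions}
Let $\ell=nr$, with $n$ a large power of two. We take $r\to\infty$ first and $n\to\infty$ afterwards. Write $\Lambda_m=[-m,m)^2$, and set
\[
R_1=\Lambda_{4\ell},\qquad R_2=\Lambda_{2L\ell}\setminus\Lambda_{L\ell/4},\qquad R=R_1\cup R_2 .
\]
Define a probability measure on pairs $(j,\f)$, $j\in\Z$, by
\[
\nu(j,d\f)\propto\exp\Big\{-\frac t2\sum_{R_1}(\f_x-2\pi j)^2-\frac t2\sum_{R_2}\f_x^2\Big\}\,\tilde\mu(d\f).
\]
Let $\nu_j$ be the law of $\f$ given $j$. In continuum formulas the unit of length is $r$.

\begin{lemma}\label{gauss}
As $r\to\infty$, the joint Laplace transform of $(\bar\f_B)_{B\subset R}$ under $\nu_0$ converges to that of the block averages of the centered Gaussian field with covariance
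\[
\mathcal G=(-a^{-1}\Delta+K^{-2}1_R)^{-1}.
\]
\end{lemma}
\begin{proof}
Let $\Theta_\e$ be the weight that defines $\nu_0$, with $\f$ replaced by its averages over blocks of side $\e r$. Let $1/\beta_\e=\tau+C\e^2$. By \eqref{poincare}, after normalization,
\[
\Theta_\e\tilde\mu_\beta\preceq\nu_0\preceq\Theta_\e\tilde\mu_{\beta_\e}.
\]
Let $f$ be a combination of the $u_B$, $B\subset R$. The sum of $\Theta_\e e^{\f(f)}$ over all $2\pi$ shifts is a bounded continuous periodic function of finitely many averages. By \eqref{clt}, their differences converge to those of a Gaussian free field. By Lemma \ref{conseq}a, their common constant becomes independent and uniform modulo $2\pi$.

So the Laplace transforms of the two outer measures have Gaussian limits. Their quadratic forms are $a'^{-1}\|\nabla h\|^2+K^{-2}\|P_\e h\|_R^2$, where $P_\e$ is block averaging and $a'$ is $a(\beta)$ or $a(\beta_\e)$. As $\e\to0$, both forms are within a factor $1+o(1)$ of $\mathcal G^{-1}$, because $a$ is continuous at $\beta$. Lemma \ref{ineq}a concludes the proof.
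\end{proof}

The measure $\nu_j$ is the tilt of $\nu_0$ by $\exp\{2\pi jt\sum_{R_1}\f_x\}$. Lemma \ref{gauss} therefore has two consequences.

First, $\nu(j)/\nu(0)\to e^{-(2\pi j)^2/2\Sigma}$, where
\[
\Sigma^{-1}=\min_h\Big\{a^{-1}\|\nabla h\|^2+K^{-2}\|h-1\|_{R_1}^2+K^{-2}\|h\|_{R_2}^2\Big\}.
\]
Comparison with $z=0$ bounds these ratios by a Gaussian in $j$, uniformly in $r$. A logarithmic trial function, equal to $1$ on $R_1$ and $0$ on $R_2$, gives $\Sigma\ge\frac a{2\pi}\ln L-C$, uniformly in $n$. By Poisson's formula,
\begin{equation}\label{theta}
\lim_{r\to\infty}\nu(\cos2\pi\eta j)=\frac{\sum_{m\in\Z}e^{-\Sigma(\eta-m)^2/2}}{\sum_{m\in\Z}e^{-\Sigma m^2/2}}\le CL^{-a\|\eta\|^2/4\pi}.
\end{equation}
This is where $\|\eta\|$ takes the place of $\eta$.

Second, under $\nu_j$ the means and covariances of the block averages converge. The kernel $\mathcal G$ is the Green function of a Brownian motion killed at rate $K^{-2}$ in $R$, and $\mathcal G1_R=K^2$. The limiting mean is $2\pi j$ times the probability of being killed in $R_1$. Let $B$ meet $\{|x|=L\ell/2\}$ and let $B'$ meet $\{|x|=L\ell\}$. Starting from either block, the motion must travel a distance $cn$ inside $R_2$ to reach the other block or $R_1$. Hence
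\[
\lim_{r\to\infty}\nu_j(\bar\f_B\bar\f_{B'})\le C(1+j^2)e^{-cn}.
\]
There are at most $CL^2n^2$ such pairs. By Lemma \ref{crossing}, the $\nu_j$-probability that $\{|x|\le L\ell/2\}$ is connected to $\{|x|\ge L\ell\}$ at level $0$ tends to zero in our order of limits.

The field $\f-2\pi j$ has a law of the same form, with the external field in $R_2$. So the same conclusion holds for connections from $\{|x|\le\ell\}$ to $\{|x|\ge2\ell\}$ at level $2\pi j$. Let $E$ be the event that neither connection occurs. The law of $j$ is tight, since at fixed $L$ the number $\Sigma$ decreases with $n$ by scaling. Therefore
\begin{equation}\label{cut}
\lim_{n\to\infty}\liminf_{r\to\infty}\nu(E)=1 .
\end{equation}

\subsection{Proof of Lemma \ref{annulus}}
Let $\cC_1$ be the union of the clusters at level $2\pi j$ that meet $\{|x|\le\ell\}$. Let $\cC_2$ be the union of the clusters at level $0$ that meet $\{|x|\ge L\ell\}$. These two sets determine $E$, and on $E$ they are far apart. Condition on both sets, on $\f-2\pi j$ in $\cC_1$, and on $\f$ in $\cC_2$. We do not condition on $j$. The weight of the revealed data does not depend on $j$, because on $E$ the set $\cC_1$ avoids $R_2$ and $\cC_2$ avoids $R_1$.

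As in Lemma \ref{clusters}b, the conditional law of $j$ and the remaining field is a mixture. Each of its components is obtained from $\pi_\ell$ by imposing $\f=2\pi j$ on $\cC_1$ and $\f=0$ on $\cC_2$, and by adding to $Q$ nonnegative multiples of $(\f_x-2\pi j)^2$ and $\f_x^2$. So each component is $\succeq\pi_\ell$, and Lemma \ref{ineq}a gives
\[
\pi_\ell(\cos2\pi\eta j)\le\nu(\cos2\pi\eta j\mid E).
\]
The lemma follows from \eqref{theta} and \eqref{cut}. \qed

\appendix
\section{Proof of the Correlation Inequalities}\label{app}
Let $\f$ and $\f'$ be independent, with laws $\mu\preceq\mu'$. Set $\psi=\f+\f'$ and $\chi=\f-\f'$. Up to a constant, the logarithm of their joint density is
\begin{multline*}
-\tfrac18(Q+Q')(\psi)-\tfrac18(Q+Q')(\chi)+\tfrac14(Q'-Q)(\psi,\chi)\\
+\sum_j\Big[(z_j+z_j')\cos\tfrac{\psi(a_j)}2\cos\tfrac{\chi(a_j)}2+(z_j'-z_j)\sin\tfrac{\psi(a_j)}2\sin\tfrac{\chi(a_j)}2\Big].
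\end{multline*}
The terms that couple $\psi$ and $\chi$ form a positive semidefinite kernel, and so does their exponential. Hence $[G,H]=\EE\,G(\psi)H(\chi)$ is a symmetric nonnegative bilinear form on real functions. Write $l_f(\psi)=\psi(f)$.

\emph{Part a.} We have
\begin{gather*}
F'(f)-F(f)=2[\sin l_{f/2},\sin l_{f/2}],\qquad V(f)-V'(f)=[l_f,l_f],\\
M(f)-M'(f)=2[\sinh l_{f/2},\sinh l_{f/2}].
\end{gather*}
Comparison with $z_j=0$ gives $F>0$.

\emph{Part b.} If $\mu=\mu'$, then $[\cos l_f,\cos l_g]=F(f+g)F(f-g)$. The Cauchy--Schwarz inequality, applied with $(f+g)/2$ and $(f-g)/2$, is \eqref{rsd}. In particular $F(f)\ge F(2^{-n}f)^{4^n}\to e^{-V(f)/2}$. The same argument with $\cosh$ gives $M\ge e^{V/2}$. Inserting $F(g)\ge e^{-V(g)/2}$ into \eqref{rsd} shows that $\ln F+V/2$ is midpoint convex, hence convex. Expanding the logarithm of \eqref{rsd} to fourth order shows that the joint cumulant of $\f(f),\f(f),\f(g),\f(g)$ is nonnegative. This is the last claim.

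\emph{Part c.} A direct computation gives
\[
[l_f,\sin l_{tf}]=F(tf)F'(tf)\,\partial_t\ln\frac{F'(tf)}{F(tf)} .
\]
By the Cauchy--Schwarz inequality the left side is at most $\sqrt{V(f)-V'(f)}$. Also $F(tf)F'(tf)\ge e^{-V(f)}$ for $0\le t\le1$. Integrate over $t$.

\emph{Part d.} Now let $\f$ and $\f'$ have laws proportional to $G_\theta\mu$ and $G_0\mu$. Since
\[
\cos(\f(u)-\theta)+\cos\f'(u)=2\cos\tfrac{\psi(u)-\theta}2\cos\tfrac{\chi(u)-\theta}2,
\]
the form $[\cdot,\cdot]$ is still nonnegative. The derivative of $\ln(\la G_\theta\ra/\la G_0\ra)$ along $Q+t\f(f)^2$ is
\[
-\tfrac12\EE\big[\f(f)^2-\f'(f)^2\big]=-\tfrac12[l_f,l_f]\le0 .
\]
Every nonnegative quadratic form is a sum of such squares. \qed

\end{document}
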